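\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\LARGE\bf The Signed Small Ball Inequality in Dimension Three with Application to the Star Discrepancy}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip
{\large\bf Summary}
\end{center}

We study how large a hyperbolic Haar sum, or the discrepancy function of a point set, must be in the supremum norm. In dimension three, the known lower bounds improve on the mean square bound by a small power, whereas the conjectured improvement is the power $1/2$. We prove the conjectured bounds. Every sum $\sum\pm h_R$ over the dyadic boxes of volume $2^{-n}$ has supremum norm at least $cn^{3/2}$, which is sharp. Every set of $N$ points in the unit cube has star discrepancy at least $c(\log N)^{3/2}$, even if the points carry arbitrary weights. For general coefficients, we obtain the small ball inequality in weak type, and in its usual form up to a factor $\log n$. Our method treats a function on the cube as a sequence of surfaces, removes a trend from each surface, and controls the test measure with one quadratic penalty for each coordinate.

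\section{Introduction}\label{sec:intro}

Numerical integration and experimental design both call for finite sets that fill a cube as evenly as possible. For points $\zeta_1,\dots,\zeta_N\in[0,1]^d$, evenness is measured by the discrepancy function
\begin{equation}\label{eq:disc}
D_N(z)=\sum_{q=1}^N \one\{\zeta_q\in[0,z)\}-Nz_1\cdots z_d ,\qquad z\in[0,1]^d,
\end{equation}
where $[0,z)$ is the box anchored at the origin. The norm $\|D_N\|_\infty$ is called the star discrepancy. There are sets with $\|D_N\|_\infty\le C(\log N)^{d-1}$ (Halton, 1960), and every set satisfies $\|D_N\|_2\ge c(\log N)^{(d-1)/2}$ (Roth, 1954). The gap was closed for $d=2$ by Schmidt (1972). For $d\geq3$ it is a central open problem of the subject (Beck and Chen, 1987).

The usual tool for lower bounds is the tensor product Haar system. For a dyadic interval $I$, let $h_I$ be $-1$ on its left half, $1$ on its right half and $0$ elsewhere. For a dyadic box $R\subset[0,1]^d$, let $h_R$ be the product of the Haar functions of its sides. The small ball conjecture states that
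\begin{equation}\label{eq:sbc}
2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|\le Cn^{(d-2)/2}\Big\|\sum_{|R|=2^{-n}}\alpha_Rh_R\Big\|_\infty .
\end{equation}
Its case $\alpha_R=\pm1$, known as the signed small ball conjecture, asks for a supremum of order at least $n^{d/2}$. The companion conjecture for point sets is $\|D_N\|_\infty\ge c(\log N)^{d/2}$. See Bilyk and Lacey (2013) for a survey.

For $d=2$, inequality \eqref{eq:sbc} is due to Talagrand (1994). Both planar results have proofs by Riesz products (Hal\'asz, 1981; Temlyakov, 1995). These proofs rely on the fact that two distinct intersecting rectangles of equal area have no side in common, so that the product of their Haar functions is again a Haar function. Dimension three is difficult because this product rule fails.

Several papers have made progress despite this obstacle. In Beck (1989), Roth's bound for $d=3$ was improved by a power of $\log\log N$. In Bilyk and Lacey (2008), the bound $(\log N)^{1+\eta}$ was proved for a small $\eta>0$, and it was extended to higher dimensions in Bilyk et al.\ (2008). In Puchhammer (2018), any $\eta<1/(32+4\sqrt{41})\approx0.017$ was shown to be admissible. For signed sums in dimension three, the bound $n^{9/8}$ was obtained in Bilyk et al.\ (2010), under a restriction on the first side of the boxes.

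These are the best exponents known to us. Here we reach the conjectured exponent $3/2$ in dimension three, both for signed sums (Proposition~\ref{prop:haar}) and for point sets (Proposition~\ref{prop:disc}).

Our approach has a formal resemblance to that of Mart\'inez-Hern\'andez and Genton (2020). To estimate a trend in a sequence of curves, they fit a tensor product surface and control it with marginal penalties in the sense of Wood (2006). Each penalty measures quadratic roughness in one direction and averages it over the other. They then subtract the trend and study the residuals. Quadratic quantities of a similar form control our test measure on the cube. The control is one direction at a time, so no product of Haar functions has to be expanded.

Several ingredients have their own history. The use of empty boxes goes back to Roth (1954). Arguments that treat the digits of one coordinate sequentially appear in Bilyk et al.\ (2010). Bounding conditional biases by relative entropy is the basis of the method of Marton (1996). Conditioning on noisy observations that carry little information is familiar from Eldan (2020) and El Alaoui and Montanari (2022).

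Section~\ref{sec:model} sets up the model and the penalties. Section~\ref{sec:theory} states two general inequalities, and Section~\ref{sec:app} applies them to Haar sums and to point sets. Section~\ref{sec:discussion} discusses what remains open. All proofs are in the Appendix.

\section{Interactions on the Discrete Cube}\label{sec:model}

\subsection{Preliminaries}

Fix an integer $n\ge1$, and put $L=n+1$ and $s=\sqrt L$. Let $\Omega$ be the set of triples $\omega=(w,x,y)$ with $w,x,y\in\{-1,1\}^L$, whose digits are indexed by $0,\dots,n$. We write $x_{<j}=(x_0,\dots,x_{j-1})$. The symbol $\E_0$ denotes expectation under the uniform measure on $\Omega$, and norms of functions on $\Omega$ refer to this measure.

A \emph{shape} is a triple $(i,j,k)$ of nonnegative integers with $i+j+k=n$. There are $L(L+1)/2$ shapes. A \emph{cell} of shape $(i,j,k)$ is a subset $R\subset\Omega$ obtained by fixing $w_{<i}$, $x_{<j}$ and $y_{<k}$. It has uniform measure $2^{-n}$, and we set $h_R=w_ix_jy_k\one_R$. Through binary expansions, the cells are the dyadic boxes of volume $2^{-n}$ in $[0,1]^3$, and $h_R$ is the Haar function of the box.

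We denote Shannon entropy by $\Ent$ and mutual information by $\Inf$, both with natural logarithms. Besides the chain rule and the data processing inequality, we use the following standard facts (Cover and Thomas, 2006). Here $U$ is an arbitrary random element.
\begin{itemize}
\item[(E1)] For a random $y\in\{-1,1\}^L$, Pinsker's inequality and the chain rule give
\[
\sum_k\E\{\E(y_k\mid U,y_{<k})^2\}\le2\{L\log2-\Ent(y\mid U)\}.
\]
\item[(E2)] If $O$ and $Z$ are conditionally independent given $(U,y)$, then
\[
\Inf(y;O,Z\mid U)\le \Inf(y;O\mid U)+\Inf(y;Z\mid U).
\]
\item[(E3)] For any fixed law $\nu$, $\Inf(y;O\mid U)$ is at most the expected relative entropy, with respect to $\nu$, of the conditional law of $O$ given $(U,y)$.
\item[(E4)] If $X$ has covariance matrix $\Sigma$ and $\gamma$ is an independent standard normal vector, then $\Inf(X;X+\gamma)\le\frac12\log\det(\mathrm{Id}+\Sigma)$.
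\item[(E5)] A discrete law with entropy $\ell$ has an atom of mass at least $e^{-\ell}$.
\end{itemize}

\subsection{A sequence of surfaces with trend}

Let $R$ be a cell of shape $(i,j,k)$. We say that $f:\Omega\to\mathbb R$ has \emph{interaction $\alpha$ on $R$} if there are functions $u_1,u_2,u_3$ such that
\begin{equation}\label{eq:inter}
f=\alpha\,w_ix_jy_k+u_1(x,y)+u_2(w,y)+u_3(w,x)\qquad\text{on }R .
\end{equation}
Interactions are additive in $f$. The following functions have interaction zero on $R$:
\begin{itemize}
\item[(a)] the indicator of any cell;
\item[(b)] $h_{R'}$ for any cell $R'\ne R$;
\item[(c)] $w_{i'}x_{j'}y_{k'}$, whenever $i'+j'+k'\le n$ and $(i',j',k')\ne(i,j,k)$.
\end{itemize}
In (a), some index of the other cell is at most the corresponding index of $R$. In (c), and in (b) when the shapes differ, some index is strictly smaller. In these cases the restriction of the function to $R$ does not depend on the corresponding variable. In (b) with equal shapes, $h_{R'}$ vanishes on $R$.

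\begin{assumption}\label{A1}
There is a family $\cR$ of cells such that, on each $R\in\cR$, the function $f$ has an interaction $\alpha_R$ with $1\le|\alpha_R|\le2$.
\end{assumption}

Nothing is assumed about $f$ on the other cells. We write $\cA=\sum_{R\in\cR}\one_R$, so that $\E_0\cA=2^{-n}\#\cR$.

For any function $g$ on $\Omega$, let $g_i=\E_0(w_ig\mid w_{<i},x,y)$. Then
\begin{equation}\label{eq:mart}
g=\E_0(g\mid x,y)+\sum_{i=0}^n w_ig_i .
\end{equation}
For fixed $w$, we regard $g_0,\dots,g_n$ as a sequence of surfaces in $(x,y)$. If $R\in\cR$ has shape $(i,j,k)$, then \eqref{eq:inter} shows that
\[
f_i=A_R(y)+B_R(x)+\alpha_Rx_jy_k\qquad\text{on }R
\]
for some functions $A_R$ and $B_R$. Thus $f_i$ is locally an additive trend, which may be arbitrarily large, plus a tensor product term.

For $j+k\le n$, put $i=n-j-k$, and let $R$ be the cell of shape $(i,j,k)$ that contains $\omega$. If $R\in\cR$, set
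\[
\chi_{jk}=1,\qquad\alpha_{jk}=\alpha_R,\qquad A_{jk}=A_R(y),\qquad B_{jk}=B_R(x).
\]
If $R\notin\cR$, or if $j+k>n$, set all four quantities to zero. Products with $\chi_{jk}=0$ are read as zero. Then $\cA=\sum_{j,k}\chi_{jk}$ and
\begin{equation}\label{eq:model}
\chi_{jk}f_{n-j-k}=A_{jk}+B_{jk}+\alpha_{jk}x_jy_k .
\end{equation}
Here $\chi_{jk}$ and $\alpha_{jk}$ depend only on $(w,x_{<j},y_{<k})$, the term $A_{jk}$ only on $(w,x_{<j},y)$, and the term $B_{jk}$ only on $(w,x,y_{<k})$.

\subsection{Marginal penalties}

Let $\mu$ be a probability measure on $\Omega$, and let $\cK$ be its relative entropy with respect to the uniform measure. Draw $\omega$ from $\mu$. Let $\gamma_i'$, $\gamma_i''$ and $e_i$, for $0\le i\le n$, be independent of each other and of $\omega$. The $\gamma'_i$ have density $\frac12e^{-|u|}$, and the other variables are standard normal. Put $\gamma_i=\gamma_i'+\gamma_i''$. From now on, $\E$, $\Ent$ and $\Inf$ refer to this probability space. Since $\Ent(\omega)=3L\log2-\cK$, we have
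\begin{equation}\label{eq:ent}
\Ent(x\mid w,y)\ge L\log2-\cK,\qquad \Ent(y\mid w,x)\ge L\log2-\cK .
\end{equation}

We observe the surfaces with noise, and we measure the information in these observations by
\[
O_i=f_i/s+\gamma_i,\qquad J=\Inf(y;O\mid w,x).
\]
The penalty in the direction $x$ is
\[
P_x=\sum_{j}\E\delta_j^2,\qquad \delta_j=\E(x_j\mid w,y,x_{<j}).
\]
The $\delta_j$ are normalized Haar coefficients of the slice of $\mu$ at fixed $(w,y)$. Thus $P_x$ is a quadratic roughness in $x$, averaged over the other coordinates. The penalty in the direction $y$ is computed after revealing $O$ and the noisy coefficients $Z_j=\delta_j+e_j$:
\[
P_y=\sum_k\E m_k^2,\qquad m_k=\E(y_k\mid w,x,O,Z,y_{<k}).
\]

Both penalties are controlled by entropy. By (E1) and \eqref{eq:ent}, $P_x\le2\cK$. By (E3) with $\nu$ standard normal, $\Inf(y;Z\mid w,x)\le P_x/2\le\cK$. By (E1), (E2) and \eqref{eq:ent}, $P_y\le2\{\cK+J+\Inf(y;Z\mid w,x)\}$. In summary,
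\begin{equation}\label{eq:pen}
P_x\le2\cK,\qquad P_y\le4(\cK+J).
\end{equation}

\section{Theoretical Properties}\label{sec:theory}

\subsection{Information bound}

Our first result says that, if many interactions are present, then either $\mu$ is far from uniform or the noisy surfaces reveal much about $y$.

\begin{prop}\label{prop:info}
There is an absolute constant $C_1\ge1$ such that, under Assumption~\ref{A1} and for every probability measure $\mu$ on $\Omega$,
\[
\E\cA\le C_1L(\cK+J).
\]
\end{prop}

\begin{rem}
The proof predicts $y_k$ from $(w,x,O,Z,y_{<k})$. In model \eqref{eq:model}, the trend $B_{jk}$ is known and can be subtracted. The trend $A_{jk}$ is estimated from the earlier residuals, and what is left of it averages out against $x_j-Z_j$. Revealing $Z$ is what makes this martingale difference available to the predictor.
\end{rem}

\subsection{Norm bound}

To cover the discrepancy function, we allow for a small trilinear remainder.

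\begin{assumption}\label{A2}
The function $t=\sum_{i,j,k=0}^nt_{ijk}w_ix_jy_k$ has constant coefficients, and $\sum_j|t_{ijk}|\le\varepsilon$ for all $i$ and $k$.
\end{assumption}

\begin{prop}\label{prop:norm}
Under Assumptions~\ref{A1} and~\ref{A2}, for $2\le p\le L$,
\[
\|f+t\|_p\ge\frac{\sqrt p}{8e}\Big(\frac{2\,\E_0\cA}{C_1L}-\varepsilon L\Big).
\]
\end{prop}

\begin{rem}
Proposition~\ref{prop:info} counts cells under $\mu$, whereas Proposition~\ref{prop:norm} counts them under the uniform measure. We pass from one to the other by adding a multiple of $\cA$ to $f$. By (a), this changes no interaction.
\end{rem}

\section{Applications}\label{sec:app}

In this section the dimension is three, and $c$ and $C$ denote positive absolute constants.

\subsection{The small ball inequality}

\begin{prop}\label{prop:haar}
Let $n\ge1$, and let $S=\sum_{|R|=2^{-n}}\alpha_Rh_R$ on $[0,1]^3$, with real coefficients.
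\begin{itemize}
\item[(i)] For every $u>0$,
\[
u\,2^{-n}\#\{R:|\alpha_R|\ge u\}\le C\sqrt n\,\|S\|_\infty .
\]
In particular, \eqref{eq:sbc} holds whenever all $\alpha_R\in\{-1,0,1\}$.
\item[(ii)] If all $\alpha_R=\pm1$, then $\|S\|_\infty\ge cn^{3/2}$. For some choice of signs, $\|S\|_\infty\le Cn^{3/2}$.
\item[(iii)] For arbitrary coefficients, $2^{-n}\sum_R|\alpha_R|\le C\sqrt n\,\log(n+1)\,\|S\|_\infty$.
\end{itemize}
\end{prop}

Part (ii) is the signed small ball conjecture in dimension three.

\subsection{The star discrepancy}

\begin{prop}\label{prop:disc}
Let $N\ge2$, let $\zeta_1,\dots,\zeta_N\in[0,1]^3$, and let $\beta_1,\dots,\beta_N$ be real numbers. Put
\[
D(z)=\sum_{q=1}^N\beta_q\one\{\zeta_q\in[0,z)\}-Nz_1z_2z_3 .
\]
Then, for $2\le p\le\infty$,
\[
\|D\|_{L^p([0,1]^3)}\ge c\,\sqrt{\min(p,\log N)}\;\log N .
\]
In particular, the function \eqref{eq:disc} satisfies $\|D_N\|_\infty\ge c(\log N)^{3/2}$.
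\end{prop}

\begin{rem}
It follows that every cubature rule with $N$ nodes in $[0,1]^3$, whatever its weights, makes an error of at least $cN^{-1}(\log N)^{3/2}$ on the indicator of some anchored box.
\end{rem}

\section{Discussion}\label{sec:discussion}

We have bounded a function on the cube from below by the number of dyadic boxes on which it has a three-way interaction. The test measure is a product over the digits of one coordinate, and it is controlled in the other two coordinates by marginal penalties. This gives the conjectured exponent $3/2$ for signed Haar sums and for the star discrepancy in dimension three.

Three questions are not settled here. First, for general coefficients we obtain \eqref{eq:sbc} only up to a factor $\log n$. Second, Proposition~\ref{prop:disc} does not determine the optimal order of the star discrepancy, which lies between $(\log N)^{3/2}$ and $(\log N)^2$. Third, our argument does not cover $d\ge4$. In that case model \eqref{eq:model} has at least three trend terms, whereas our predictor can subtract one and average out one more.

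\appendix
\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:info}}

Write $\bar A=\E\cA$, $\Delta=\cK+J$ and $\cA_k=\sum_j\chi_{jk}\le L$. We may assume that
\begin{equation}\label{eq:wlog}
L\Delta<\bar A,
\end{equation}
since otherwise there is nothing to prove. Define the residuals
\begin{equation}\label{eq:W}
W_{jk}=\chi_{jk}\Big(O_{n-j-k}-\frac{B_{jk}}s\Big)
=\frac{A_{jk}+\alpha_{jk}x_jy_k}{s}+\chi_{jk}\gamma_{n-j-k},
\end{equation}
where the second equality is \eqref{eq:model}. By the first expression, $W_{jk}$ is a function of $(w,x,O,y_{<k})$. By the second, it is a function of $(w,y,\gamma,x_{\le j})$. Put
\[
V_{jk}=\lfloor W_{jk}\rfloor,\qquad
\cC_{jk}=\sigma\big(w,\;y_{<k},\;x_{<j},\;V_{0k},\dots,V_{j-1,k}\big).
\]
Let $c_{jk}$ be a most likely value of $V_{jk}$ given $\cC_{jk}$, say the smallest one. This is our estimate of the remaining trend.

\medskip\noindent
\emph{Step 1: the estimate is often correct.} We show that, for an absolute constant $\kappa\in(0,1)$,
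\begin{equation}\label{eq:mode}
\sum_{j,k}\mathbb P(\chi_{jk}=1,\;V_{jk}=c_{jk})\ge\kappa\bar A .
\end{equation}
Fix $k$, and write $V=(V_{0k},\dots,V_{nk})$. The chain rule in the order $x_0,V_{0k},x_1,V_{1k},\dots$ gives
\begin{equation}\label{eq:chain}
\sum_j\Ent(x_j\mid\cC_{jk})+\sum_j\Ent(V_{jk}\mid\cC_{jk},x_j)
=\Ent(x\mid w,y_{<k})+\Ent(V\mid w,x,y_{<k}).
\end{equation}
We have $\cC_{jk}\subset\sigma(w,y,\gamma,x_{<j})$, and $\gamma$ is independent of $\omega$. Hence the first sum is at least $\Ent(x\mid w,y)\ge L\log2-\cK$. Also, $\Ent(x\mid w,y_{<k})\le L\log2$.

Let $h_0=\sup_{u\in\mathbb R}\Ent(\lfloor u+\gamma_0\rfloor)$. This constant is finite, because the integer variables $\lfloor u+\gamma_0\rfloor-\lfloor u\rfloor$ have uniformly bounded first absolute moments. By \eqref{eq:W} and subadditivity, $\Ent(V\mid\omega)\le h_0\E\cA_k$. Since $V$ is a function of $(w,x,O,y_{<k})$,
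\begin{align*}
\Ent(V\mid w,x,y_{<k})&=\Ent(V\mid\omega)+\Inf(y;V\mid w,x,y_{<k})\\
&\le h_0\E\cA_k+\Inf(y;O\mid w,x,y_{<k})\le h_0\E\cA_k+J .
\end{align*}
Therefore \eqref{eq:chain} yields $\sum_j\Ent(V_{jk}\mid\cC_{jk},x_j)\le\Delta+h_0\E\cA_k$.

The variable $\chi_{jk}$ is $\cC_{jk}$-measurable, and $V_{jk}=0$ when $\chi_{jk}=0$. Hence $\Inf(V_{jk};x_j\mid\cC_{jk})\le(\log2)\E\chi_{jk}$. We add these terms, sum over $k$ and use \eqref{eq:wlog} to obtain
\[
\sum_{j,k}\Ent(V_{jk}\mid\cC_{jk})\le L\Delta+(h_0+\log2)\bar A\le(h_0+2)\bar A .
\]
Let $\ell_{jk}$ be the entropy of the conditional law of $V_{jk}$ given $\cC_{jk}$, so that $\E\ell_{jk}=\Ent(V_{jk}\mid\cC_{jk})$. By (E5) and Jensen's inequality, the left side of \eqref{eq:mode} is at least
\[
\sum_{j,k}\E(\chi_{jk}e^{-\ell_{jk}})\ge\bar A\exp\Big\{-\frac1{\bar A}\sum_{j,k}\E(\chi_{jk}\ell_{jk})\Big\}\ge\bar A\,e^{-h_0-2}.
\]
This proves \eqref{eq:mode} with $\kappa=e^{-h_0-2}$.

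\medskip\noindent
\emph{Step 2: a predictor of $y_k$.} Let $\psi(u)=\max\{-5,\min(u,5)\}$, and define
\[
T_k=\sum_j\operatorname{sgn}(\alpha_{jk})\,(x_j-Z_j)\,\psi(W_{jk}-c_{jk}),
\]
with $\operatorname{sgn}0=0$. Every factor is a function of $(w,x,O,Z,y_{<k})$. Consequently,
\begin{equation}\label{eq:proj}
\E(y_kT_k)=\E(m_kT_k).
\end{equation}

We now compute the left side in the other direction, with the filtration
\[
\cF_j=\sigma(w,y,\gamma,x_{<j},e_{<j}).
\]
The variables $y_k$, $\chi_{jk}$, $\alpha_{jk}$, $c_{jk}$ and $\delta_j$ are $\cF_j$-measurable. Given $\cF_j$, the sign $x_j$ has mean $\delta_j$, and $e_j$ is an independent standard normal variable. By \eqref{eq:W},
\[
W_{jk}-c_{jk}=U_{jk}+\alpha_{jk}x_jy_k/s
\]
for an $\cF_j$-measurable variable $U_{jk}$.

Let $d_{jk}$ be $y_k$ times the $j$th term of $T_k$. It is $\cF_{j+1}$-measurable. For any function $\phi$ on $\{-1,1\}$,
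\[
\E\{(x_j-\delta_j-e_j)\phi(x_j)\mid\cF_j\}=\tfrac12(1-\delta_j^2)\{\phi(1)-\phi(-1)\}.
\]
It follows that
\[
v_{jk}:=\E(d_{jk}\mid\cF_j)=\frac{1-\delta_j^2}{2}\Big\{\psi\Big(U_{jk}+\frac{|\alpha_{jk}|}s\Big)-\psi\Big(U_{jk}-\frac{|\alpha_{jk}|}s\Big)\Big\}.
\]
Since $\psi$ is nondecreasing and $1$-Lipschitz, $0\le v_{jk}\le2\chi_{jk}/s$.

Suppose that $\chi_{jk}=1$ and $V_{jk}=c_{jk}$. Then one of the two arguments of $\psi$ above lies in $[0,1)$, and the other is within distance $4$ of it. On this range $\psi$ is the identity, so $v_{jk}\ge(1-\delta_j^2)/s$. Hence, in all cases,
\[
s\,v_{jk}\ge\one\{\chi_{jk}=1,\;V_{jk}=c_{jk}\}-\delta_j^2 .
\]
We take expectations, sum, and use \eqref{eq:mode} to obtain
\begin{equation}\label{eq:signal}
s\sum_k\E(y_kT_k)\ge\kappa\bar A-LP_x .
\end{equation}

Next, we bound the second moment of $T_k$. We have $\E(d_{jk}^2\mid\cF_j)\le50\chi_{jk}$, so the martingale sum $\sum_j(d_{jk}-v_{jk})$ has second moment at most $50\E\cA_k$. Moreover, $(\sum_jv_{jk})^2\le4\cA_k^2/L\le4\cA_k$. Since $y_kT_k=\sum_jd_{jk}$, we get
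\begin{equation}\label{eq:noise}
\sum_k\E T_k^2\le108\,\bar A .
\end{equation}

\medskip\noindent
\emph{Step 3: conclusion.} By \eqref{eq:proj}, \eqref{eq:signal}, \eqref{eq:noise} and the Cauchy--Schwarz inequality,
\[
\kappa\bar A\le LP_x+\sqrt{108\,\bar A\,LP_y}.
\]
By \eqref{eq:pen} and \eqref{eq:wlog}, the right side is at most $2L\Delta+\sqrt{432\,\bar AL\Delta}\le23\sqrt{\bar AL\Delta}$. The proposition follows with $C_1=(23/\kappa)^2$. \hfill$\square$

\subsection{Proof of Proposition~\ref{prop:norm}}

Put
\[
a=\sqrt{p/L}\le1,\qquad \lambda=\frac{a}{2C_1s},\qquad \tilde f=f+\lambda\cA,\qquad g=\tilde f+t .
\]
By (a), $\tilde f$ satisfies Assumption~\ref{A1} with the same family $\cR$. Let $\varphi(u)=\max\{-1,\min(u,1)\}$, and let $\mu$ have density
\[
\rho=\prod_{i=0}^n\{1+a\,w_i\,\varphi(g_i/s)\}
\]
with respect to the uniform measure. Since $g_i$ depends only on $(w_{<i},x,y)$, this is a probability density. Under $\mu$, the pair $(x,y)$ is uniform, and $\E(w_i\mid w_{<i},x,y)=a\varphi(g_i/s)$. Define
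\[
Q=\sum_i\E\min\{(g_i/s)^2,|g_i/s|\}.
\]
Because $u\varphi(u)=\min(u^2,|u|)$, expansion \eqref{eq:mart} gives
\begin{equation}\label{eq:gain}
\E g-\E_0g=asQ .
\end{equation}
Because $\log(1+u)\le u$, we also have
\[
\cK=\E\log\rho\le a^2\sum_i\E\varphi(g_i/s)^2\le Q .
\]

We now bound the information $J$ for the function $\tilde f$. Its observations are $O=O'+O''$, where
\[
O_i'=g_i/s+\gamma_i',\qquad O_i''=-t_i/s+\gamma_i''.
\]
By data processing and (E2),
\[
J\le\Inf(y;O'\mid w,x)+\Inf(y;O''\mid w,x).
\]
The relative entropy of the law of $u+\gamma_0'$ with respect to that of $\gamma_0'$ is $|u|+e^{-|u|}-1\le\min(u^2,|u|)$. By (E3), the first term is at most $Q$.

For the second term, note that $t_i=(My)_i$, where $M_{ik}=\sum_jt_{ijk}x_j$. The matrix $M$ depends only on $x$, and its Frobenius norm is at most $\varepsilon L$. Let $\Sigma$ be the conditional covariance matrix of $y$ given $(w,x)$, whose trace is at most $L$. The singular values $\sigma_r$ of $M\Sigma^{1/2}/s$ satisfy
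\[
\sum_r\sigma_r\le\|M\|_F\,\|\Sigma^{1/2}\|_F/s\le\varepsilon L .
\]
By (E4) and the inequality $\log(1+u^2)\le u$ for $u\ge0$, the second term is at most $\varepsilon L/2$.

Proposition~\ref{prop:info}, applied to $\tilde f$ and $\mu$, now gives $\E\cA\le C_1L(2Q+\varepsilon L/2)$. Inserting this in \eqref{eq:gain}, we find
\[
\E g-\E_0g\ge\lambda\E\cA-as\varepsilon L/4 .
\]
Since $g=f+t+\lambda\cA$, the term $\lambda\E\cA$ cancels. As $as=\sqrt p$ and $\lambda=\sqrt p/(2C_1L)$, what remains is
\begin{equation}\label{eq:gap}
\E(f+t)-\E_0(f+t)\ge\lambda\E_0\cA-\frac{as\varepsilon L}{4}
=\frac{\sqrt p}{4}\Big(\frac{2\E_0\cA}{C_1L}-\varepsilon L\Big).
\end{equation}

Finally, let $q=p/(p-1)\in(1,2]$. For $|u|\le1$, concavity gives $(1+u)^q\le(1+u)\{1+(q-1)u\}$, and hence
\[
\tfrac12\{(1+u)^q+(1-u)^q\}\le1+(q-1)u^2 .
\]
Averaging over $w_n,w_{n-1},\dots,w_0$ in turn, we obtain $\E_0\rho^q\le\exp\{(q-1)a^2L\}$. Thus $\|\rho\|_q\le\exp(a^2L/p)=e$. By H\"older's inequality, the left side of \eqref{eq:gap} is at most $2e\|f+t\|_p$. \hfill$\square$

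\subsection{Proof of Proposition~\ref{prop:haar}}

The sum $S$ depends only on the first $L$ binary digits of each coordinate, so we regard it as a function on $\Omega$. By (b), it has interaction $\alpha_R$ on every cell $R$.

(i) Apply Proposition~\ref{prop:norm} with $f=S/u$, $t=0$, $\varepsilon=0$, $p=L$ and $\cR=\{R:u\le|\alpha_R|<2u\}$. This gives
\[
2^{-n}\#\{R:u\le|\alpha_R|<2u\}\le4eC_1\sqrt L\,\|S\|_\infty/u .
\]
Summing this bound over $u,2u,4u,\dots$ proves (i).

(ii) For the lower bound, take $u=1$ in (i), and recall that there are $2^nL(L+1)/2$ boxes. For the upper bound, choose the signs independently and uniformly. At each of the $2^{3L}$ points of $\Omega$, $S$ is then a sum of at most $L^2$ independent signs. Hoeffding's inequality and a union bound give $\|S\|_\infty\le3L^{3/2}$ with positive probability.

(iii) By homogeneity, assume $\|S\|_\infty=1$. Let $\Lambda(u)=2^{-n}\#\{R:|\alpha_R|\ge u\}$. By counting, by (i), and by orthogonality, respectively,
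\[
\Lambda(u)\le\min\{L^2,\;C\sqrt L/u,\;1/u^2\}.
\]
We use these three bounds on $(0,L^{-3/2})$, $(L^{-3/2},L^{-1/2})$ and $(L^{-1/2},\infty)$, in this order. The result is
\[
2^{-n}\sum_R|\alpha_R|=\int_0^\infty\Lambda(u)\,\mathrm du\le(2+C\log L)\sqrt L .
\]
\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:disc}}

Let $b=1+4C_1\ge5$, and let $n\ge1$ be the smallest integer with $b^n\ge2N$. Put $\theta=Nb^{-n-3}$, so that $\theta\ge b^{-4}/2$. For $x\in\{-1,1\}^L$, let
\[
X(x)=\sum_{j=0}^nb^{-j-1}x_j\in[-1/4,1/4].
\]
Let $\tau$ be uniform on $[1/4,3/4]^3$, and embed $\Omega$ in the unit cube by
\[
z(\omega)=\tau+\big(X(w),X(x),X(y)\big).
\]
For each fixed $\omega$, the random point $z(\omega)$ has density at most $8$.

\medskip\noindent
\emph{Empty cells.} Let $R$ be a cell of shape $(i,j,k)$. Since $\sum_{j'\ge j}b^{-j'-1}\le b^{-j}/4$, the set $z(R)$ lies in a closed box $\tau+\Pi_R$. Here $\Pi_R$ does not depend on $\tau$ and has side lengths $b^{-i}/2$, $b^{-j}/2$ and $b^{-k}/2$. A given point lies in $\tau+\Pi_R$ with probability at most $8|\Pi_R|=b^{-n}$.

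Let $\cR$ be the random family of cells for which $\tau+\Pi_R$ contains none of the $N$ points. Each cell belongs to $\cR$ with probability at least $1/2$. Writing $\E_\tau$ for the average over $\tau$, we get
\begin{equation}\label{eq:empty}
\E_\tau\E_0\cA\ge L(L+1)/4\ge L^2/4 .
\end{equation}

\medskip\noindent
\emph{Interactions.} Fix $\tau$, and let $R\in\cR$. Each point $\zeta_q$ has a coordinate outside the corresponding side of $\tau+\Pi_R$. On $R$, the indicator $\one\{\zeta_q\in[0,z(\omega))\}$ therefore does not depend on the corresponding one of $w,x,y$. Hence the weighted count in $D(z(\omega))$ has interaction zero on $R$.

For the volume term, we expand the product and obtain
\[
\frac N\theta\,z_1(\omega)z_2(\omega)z_3(\omega)=\sum_{i,j,k=0}^nb^{\,n-i-j-k}w_ix_jy_k+\text{(terms that omit one of }w,x,y).
\]
Let $t$ be the part of the triple sum with $i+j+k>n$. It satisfies Assumption~\ref{A2} with $\varepsilon=1/(b-1)=1/(4C_1)$. By (c), the function
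\[
f(\omega)=-D(z(\omega))/\theta-t(\omega)
\]
has interaction $1$ on every $R\in\cR$, so it satisfies Assumption~\ref{A1}.

\medskip\noindent
\emph{Conclusion.} Let $2\le p\le L$. We apply Proposition~\ref{prop:norm} for each $\tau$, average over $\tau$, and use \eqref{eq:empty}:
\[
\E_\tau\|f+t\|_p\ge\frac{\sqrt p}{8e}\Big(\frac L{2C_1}-\frac L{4C_1}\Big)=\frac{\sqrt p\,L}{32eC_1}.
\]
On the other hand, Jensen's inequality and the bound on the density of $z(\omega)$ give
\[
\E_\tau\|f+t\|_p\le\theta^{-1}\big\{\E_0\E_\tau|D(z(\omega))|^p\big\}^{1/p}\le2b^4\,8^{1/p}\,\|D\|_{L^p([0,1]^3)} .
\]
Hence $\|D\|_{L^p}\ge c\sqrt p\,L$ for $2\le p\le L$. For $L<p\le\infty$, we use $\|D\|_{L^p}\ge\|D\|_{L^L}$. Since $L\ge\log N/\log b$ and $b$ is an absolute constant, the proposition follows. \hfill$\square$

\section*{References}
\begin{description}
\item Beck, J. (1989). A two-dimensional van Aardenne-Ehrenfest theorem in irregularities of distribution. \emph{Compositio Mathematica} 72, 269--339.
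\item Beck, J. and Chen, W. W. L. (1987). \emph{Irregularities of Distribution}. Cambridge University Press.
\item Bilyk, D. and Lacey, M. T. (2008). On the small ball inequality in three dimensions. \emph{Duke Mathematical Journal} 143, 81--115.
\item Bilyk, D. and Lacey, M. T. (2013). The supremum norm of the discrepancy function: recent results and connections. In \emph{Monte Carlo and Quasi-Monte Carlo Methods 2012}. Springer.
\item Bilyk, D., Lacey, M. T., Parissis, I. and Vagharshakyan, A. (2010). A three-dimensional signed small ball inequality. In \emph{Dependence in Probability, Analysis and Number Theory}. Kendrick Press.
\item Bilyk, D., Lacey, M. T. and Vagharshakyan, A. (2008). On the small ball inequality in all dimensions. \emph{Journal of Functional Analysis} 254, 2470--2502.
\item Cover, T. M. and Thomas, J. A. (2006). \emph{Elements of Information Theory}, 2nd edition. Wiley.
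\item El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. \emph{IEEE Transactions on Information Theory} 68, 7423--7426.
\item Eldan, R. (2020). Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probability Theory and Related Fields} 176, 737--755.
\item Hal\'asz, G. (1981). On Roth's method in the theory of irregularities of point distributions. In \emph{Recent Progress in Analytic Number Theory}, Vol.~2, 79--94. Academic Press.
\item Halton, J. H. (1960). On the efficiency of certain quasi-random sequences of points in evaluating multi-dimensional integrals. \emph{Numerische Mathematik} 2, 84--90.
\item Mart\'inez-Hern\'andez, I. and Genton, M. G. (2020). Nonparametric trend estimation in functional time series with application to annual mortality rates. arXiv:2001.04660.
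\item Marton, K. (1996). Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Annals of Probability} 24, 857--866.
\item Puchhammer, F. (2018). On an explicit lower bound for the star discrepancy in three dimensions. \emph{Mathematics and Computers in Simulation} 143, 158--168.
\item Roth, K. F. (1954). On irregularities of distribution. \emph{Mathematika} 1, 73--79.
\item Schmidt, W. M. (1972). Irregularities of distribution, VII. \emph{Acta Arithmetica} 21, 45--50.
\item Talagrand, M. (1994). The small ball problem for the Brownian sheet. \emph{Annals of Probability} 22, 1331--1354.
\item Temlyakov, V. N. (1995). An inequality for trigonometric polynomials and its application for estimating the entropy numbers. \emph{Journal of Complexity} 11, 293--307.
\item Wood, S. N. (2006). Low-rank scale-invariant tensor product smooths for generalized additive mixed models. \emph{Biometrics} 62, 1025--1036.
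\end{description}

\end{document}
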